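# A constant-factor approximation for disjoint paths with congestion two in minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every graph that excludes a fixed minor, a constant fraction of the value of any fractional multiflow can be routed integrally with congestion two. The demand pairs are arbitrary, capacities may be on edges or on vertices, and the algorithm is deterministic and polynomial. This proves a conjecture of Chekuri, Naves and Shepherd from 2013. For vertex capacities the result appears to be new even for planar graphs. It yields a constant-factor min–max theorem between multicuts and half-integral multiflows, and a well-linked decomposition with constant loss. The proof uses neither the graph minor structure theorem nor a grid theorem.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with capacities $c:V\cup E\to\{1,2,\dots,\infty\}$. Let $(a_i,b_i)$, $i=1,\dots,k$, be demand pairs with bounds $d_i\in\{1,2,\dots,\infty\}$, and let $\mathcal P_i$ be the set of $a_i$–$b_i$ paths. The multiflow relaxation is

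$$
\mathrm{LP}=\max\Big\{\sum_P f_P\ :\ \sum_{P\ni e}f_P\le c(e)\ \ (e\in V\cup E),\quad \sum_{P\in\mathcal P_i}f_P\le d_i\ \ (i\le k),\quad f\ge0\Big\}.
$$

We assume that this value is finite. The integer version includes maximum edge-disjoint paths, maximum vertex-disjoint paths and maximum integer multiflow. A solution has *congestion* $\gamma$ if it respects the capacities $\gamma c$.

The integrality gap is $\Omega(\sqrt{|V|})$ even in planar graphs [GVY]. There have been two main ways around this obstacle.

**Restricting the demands.** Huang, Mari, Mathieu, Schewior and Vygen [HMMSV] and Garg, Kumar and Sebő [GKS] treated instances in which $G$ together with the demand edges is planar. They obtained constant-factor approximations and constant ratios between multicuts and integer multiflows. Schlomberg, Thiele and Vygen [STV] improved the approximation factor to $3+\varepsilon$ and also handled vertex-disjoint paths. Chekuri, Naves, Poremba and Shepherd [CNPS] obtained constant factors for the larger class of pairwise-planar instances.

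**Allowing congestion.** For arbitrary demands, the best previous results known to me are as follows.

- In general graphs, the gap is polylogarithmic with edge congestion 2 [CL], and with constant vertex congestion [CE]. It is unbounded for every fixed congestion [ACG+].
- In planar graphs with edge capacities, the gap is constant with congestion 4 [CKS09], and even with congestion 2 [SS].
- In graphs of genus $g$ with edge capacities, it is $O(g\log^2(g+1))$ with congestion 3. This was proved without a polynomial algorithm [CNS].
- It is constant for edge capacities and bounded treewidth [CNS, EMPR], and for vertex capacities and bounded pathwidth [EMPR]. For edge capacities, constant bounds survive bounded clique-sums at the cost of three more units of congestion [CNS].

Chekuri, Naves and Shepherd [CNS, Conjecture 1] conjectured that *in every proper minor-closed class, the gap for edge-disjoint paths is constant when congestion 2 is allowed*. They identified the vortices of the graph minor structure theorem as the remaining obstacle to any constant congestion; see also [EMPR]. We prove the conjecture in a stronger form.

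**Theorem 1.** *Let $s,t\ge3$, and suppose $G$ has no $K_{s,t}$ minor. In deterministic polynomial time one can find an integral multiflow of value at least*

$$
\frac{\mathrm{LP}}{2^{14}\,s^5\,t^2\,10^s}
$$

*that has at most $d_i$ paths for demand $i$ and uses each vertex or edge $e$ at most $\max\{2,c(e)\}$ times.*

Since $K_{h,h}$ has a $K_h$ minor, the factor is $2^{O(h)}$ for $K_h$-minor-free graphs. Graphs of Euler genus $g$ exclude $K_{3,2g+3}$, so for them it is $O((g+1)^2)$. Only capacities equal to 1 can be exceeded. For vertex-disjoint paths I know of no earlier constant factor in planar graphs, with any constant congestion.

By the lower bounds above, neither the congestion nor the excluded minor can be dropped. In particular, a minor-closed class has constant gap with constant congestion if and only if it is proper, and then congestion 2 suffices.

The next result extends the min–max theorem of [HMMSV] to arbitrary demands and all minor-free graphs. The passage to half-integral flows is necessary by [GVY].

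**Corollary 2.** *In a $K_h$-minor-free graph with integer edge capacities and arbitrary demand pairs, the minimum capacity of a multicut is at most $2^{O(h)}$ times the maximum value of a half-integral multiflow. If all capacities are at least 2, the same holds for integral multiflows.*

Section 6 also removes the logarithmic loss from the well-linked decomposition of [CKS05] in minor-free graphs.

**Method and credit.** We repeatedly cut the graph into regions and attach to each surviving flow path a fractional tail. The tail leads to a connected set outside the region. After $s$ rounds, every enlarged path is adjacent to the same $s$ disjoint connected sets as all others in its region, so no $t$ of them are disjoint. Each of the $s$ systems of tails can be replaced by an integral single-commodity flow. The excluded minor forces two of these integral systems to intersect densely, and those two carry the final routing.

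The use of a minimal region with connected complement comes from the planar algorithm of Chekuri, Khanna and Shepherd [CKS09]. Building a $K_{s,t}$ minor over several rounds is in the spirit of Klein, Plotkin and Rao [KPR]. Two intersecting path systems are the grid-like minors of Reed and Wood [RW]. The rerouting in Lemma 7 adapts the stable-matching argument of Conforti, Hassin and Ravi [CHR], which is also used in [CL].

## 2. Preliminaries

### Packings

In Sections 3–5, only vertices have capacities. These are polynomially bounded positive integers, and every $d_i$ is 1.

A nonempty vertex set is *connected* if it induces a connected subgraph. Paths may consist of one vertex, and families of paths may have repeated members. A family is *feasible* if each vertex $v$ lies on at most $c(v)$ members. A *routing* of a set of demands consists of one path for each demand, such that each vertex $v$ lies on at most $2c(v)$ of the paths.

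An *object* is a connected set $X$ with a label $i$ such that $a_i,b_i\in X$. A *packing* $x$ is a finite list of objects with positive rational weights $x_X$, such that:

- the objects containing any vertex $v$ have total weight at most $c(v)$;
- the objects with any given label have total weight at most 1.

Its total weight is $|x|$. It is a packing *in* $U$ if all its objects lie in $U$.

We will prove the following statement.

**Theorem 3.** *Given a packing $x$ in a $K_{s,t}$-minor-free graph, one can find in polynomial time a routing of at least $|x|/(2^{12}s^5t^2\,10^s)$ demands.*

*Proof of Theorem 1 from Theorem 3.* Subdivide each edge and move its capacity to the new vertex. This creates no $K_{s,t}$ minor, because $K_{s,t}$ is simple and has minimum degree at least 3.

Compute an optimal fractional solution $f$ supported on a polynomial number $N$ of paths. If $\lfloor f\rfloor$ has value at least $\mathrm{LP}/4$, output it. Otherwise $x=(f-\lfloor f\rfloor)/3$ has value at least $\mathrm{LP}/4$ and respects the capacities

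$$
c'(v)=\min\{N,\ \max\{1,\lfloor c(v)/2\rfloor\}\}.
$$

Replace demand $i$ by $\min\{d_i,N\}$ unit demands and divide its flow equally among them. Then $x$ is a packing for $c'$. Apply Theorem 3, and note that $2c'(v)\le\max\{2,c(v)\}$. ∎

### Linkage matroids

The *network* of a graph has an arc $v^-\to v^+$ of capacity $c(v)$ for each vertex $v$. For each edge $uv$ it has arcs $u^+\to v^-$ and $v^+\to u^-$ of infinite capacity. Given *sink capacities* $\sigma(v)\in\{0,1,\dots,\infty\}$, add a node $\omega$ and arcs $v^+\to\omega$ of capacity $\sigma(v)$.

Let $Z$ be a set of terminals, each placed at a vertex. Terminals at the same vertex are distinct elements of $Z$. Call $y\in[0,1]^Z$ *sendable* if there is a flow to $\omega$ in which each terminal $z$, placed at $v$, injects $y_z$ units at $v^-$.

The subsets of $Z$ with sendable incidence vectors are the independent sets of a matroid, a gammoid [P]. Independence can be tested by a maximum flow computation. Integrality of maximum flows gives two standard facts.

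- **(G1)** An independent set has a feasible family of paths, one starting at each terminal, with at most $\sigma(v)$ paths ending at $v$.
- **(G2)** If $y$ is sendable, then $y(Z')\le\operatorname{rank}(Z')$ for all $Z'\subseteq Z$. In particular, $y(\operatorname{span}T)\le|T|$ for every $T\subseteq Z$.

### Two classical theorems

Turán's theorem says that a graph with $m$ nodes and average degree $d$ has an independent set of size at least $m/(d+1)$.

Mader's theorem [M] says that a graph of average degree at least $4\kappa$ has a $\kappa$-connected subgraph. Such a subgraph can be found in polynomial time by repeatedly splitting along separations of order less than $\kappa$, since it lies on one side of each of them.

## 3. Decomposition into cores

Given sets $B_1,\dots,B_s\subseteq U\subseteq V$, call a connected subset of $U$ *full* if it meets every $B_\ell$. A **core** consists of such sets and a nonzero packing in $U$, subject to two conditions:

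1. Every object of the packing is full.
2. There are no $t$ pairwise disjoint full sets.

The *weight* of a core is the weight of its packing. Condition 2 concerns all full sets, not only the objects. This will allow us to replace the objects by integral ones.

**Theorem 4.** *Given a packing $x$ in a $K_{s,t}$-minor-free graph, one can find in polynomial time cores with pairwise disjoint vertex sets and total weight at least $10^{-s}|x|$.*

The proof iterates the following lemma, which holds in every graph.

**Lemma 5.** *Let $x$ be a packing in $U$. One can find pairwise disjoint sets $U_1,\dots,U_r\subseteq U$ and nonzero packings $x^j$ in $U_j$ with $\sum_j|x^j|\ge|x|/10$. Every new object contains an object of $x$, and each piece $(U_j,x^j)$ satisfies one of the following.*

*(a) All objects of $x^j$ have a common vertex.*

*(b) There is a connected set $A_j\subseteq U\setminus U_j$ in which every object of $x^j$ has a neighbour.*

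*Proof.* Assume $x\ne0$. For $S\subseteq U$, let $\operatorname{in}(S)$ be the weight of the objects contained in $S$, and let $\operatorname{hit}(S)$ be the weight of those meeting $S$.

It suffices to find a set $S$ and one piece with $U_1\subseteq S$ and $|x^1|\ge\operatorname{hit}(S)/10>0$. We then discard the objects meeting $S$ and repeat in $U\setminus S$.

Let $K$ be the vertex set of a component of $G[U]$ that contains an object. Call $S\subseteq K$ *good* if $K\setminus S$ is empty or connected, and

$$
0<\operatorname{hit}(S)\le2\operatorname{in}(S).
$$

The set $K$ is good. Given a good set $S$, we will find either a piece inside $S$ of weight at least $\operatorname{in}(S)/5$, or a smaller good set. Since $\operatorname{in}(S)/5\ge\operatorname{hit}(S)/10$, this proves the lemma.

Choose $v\in S$ such that $A=(K\setminus S)\cup\{v\}$ is connected. This is possible because $K$ is connected. Put $S'=S\setminus\{v\}$.

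If the objects in $S$ that contain $v$ have weight at least $\operatorname{in}(S)/5$, they form a piece of type (a) with vertex set $S$. So assume that

$$
\operatorname{in}(S')>\tfrac45\operatorname{in}(S).
$$

Take the network of $G[S']$, with infinite sink capacity at the neighbours of $A$ and zero sink capacity elsewhere. Add a source. For each object $X\subseteq S'$, choose $r_X\in X$ and add an arc of capacity $x_X$ from the source to $r_X^-$. Let $\mu$ be the maximum flow value.

*Case 1: $\mu\ge\operatorname{in}(S')/2$.* Decompose a maximum flow into paths. For each flow path $P$ of value $\lambda$ that starts with the arc of $X$, create the object $X\cup V(P)$, with the label of $X$ and weight $\lambda/2$.

The sets $X$ contribute at most $c(u)/2$ to the load of a vertex $u$, and so do the paths $P$. No label gains weight. We obtain a packing in $S'$ of weight

$$
\mu/2\ge\operatorname{in}(S')/4\ge\operatorname{in}(S)/5.
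$$

Each of its objects has a neighbour in $A$, so it is a piece of type (b).

*Case 2: $\mu<\operatorname{in}(S')/2$.* A minimum cut consists of the source arcs of a set $\mathcal D$ of objects and the vertex arcs of a set $Y\subseteq S'$. Thus $x(\mathcal D)+c(Y)=\mu$.

Let $R$ be the vertex set of the component of $G[K]-Y$ containing $A$. Let $Y'\subseteq Y$ be the set of neighbours of $R$ in $K\setminus R$, and put

$$
T=K\setminus(R\cup Y').
$$

Then $T\subseteq S'$, and $K\setminus T$ is connected.

Consider an object $X\subseteq S'$ that avoids $Y$ and is not in $\mathcal D$. The cut separates $r_X$ from the neighbours of $A$, so $r_X\notin R$. As $X$ is connected and avoids $Y$, it lies in $T$. Therefore

$$
\operatorname{in}(T)\ge\operatorname{in}(S')-x(\mathcal D)-c(Y)=\operatorname{in}(S')-\mu>\mu .
$$

An object that meets $T$ without lying in $T$ must meet $Y'$. Hence

$$
\operatorname{hit}(T)\le\operatorname{in}(T)+c(Y)\le\operatorname{in}(T)+\mu<2\operatorname{in}(T).
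$$

So $T$ is a smaller good set. ∎

*Proof of Theorem 4.* Apply Lemma 5 with $U=V$. Set aside the pieces of type (a), and apply the lemma again inside each piece of type (b). Do this for $s$ rounds in total. The final pieces are disjoint and have total weight at least $10^{-s}|x|$.

A piece of type (a), with common vertex $v$, is a core with $B_1=\dots=B_s=\{v\}$.

Every other final piece arises from a chain $V=U^0\supseteq U^1\supseteq\dots\supseteq U^s=U$ with connected sets $A^\ell\subseteq U^{\ell-1}\setminus U^\ell$. The sets $A^1,\dots,A^s,U$ are pairwise disjoint. Let $B_\ell$ be the set of vertices of $U$ with a neighbour in $A^\ell$.

Objects only grow from round to round, so every final object meets every $B_\ell$. If there were $t$ disjoint full sets, they would form a $K_{s,t}$ minor together with $A^1,\dots,A^s$. Thus the piece is a core.

Each round extracts at most $|V|$ pieces, each after at most $|V|$ flow computations. An extraction increases the number of objects by $O(|V|+|E|)$. A common denominator of the weights at most doubles per round. So the running time is polynomial. ∎

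## 4. Two linking lemmas

Both lemmas in this section hold in every graph.

The first links both ends of many demands to a set of sinks. This can fail, for example when the two ends of each demand lie behind one vertex of capacity 1. In that event the residual network itself provides a routing.

**Lemma 6.** *Fix sink capacities, and consider the matroid on all terminals $a_i,b_i$. Let $z\in[0,1]^k$ and $W=\sum_iz_i$. Suppose that the vector with $z_i$ on each $a_i$ and zero on each $b_i$ is sendable, and likewise with the roles exchanged. Then one can find in polynomial time a set of at least $W/5$ demands for which either*

*(i) the set of all their terminals is independent, or*

*(ii) we have a routing.*

*Proof.* Choose an inclusion-maximal set $I$ of demands such that $T=\{a_i,b_i:i\in I\}$ is independent. Let

$$
D=\{i:b_i\notin\operatorname{span}T\}.
$$

Choose an inclusion-maximal $J\subseteq D$ such that $T'=T\cup\{a_j:j\in J\}$ is independent.

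By (G2) for the $b_i$, the demands outside $D$ have $z$-weight at most $2|I|$. Every $a_i$ with $i\in D$ is spanned by $T'$, so (G2) for the $a_i$ gives $z(D)\le2|I|+|J|$. Hence

$$
W\le4|I|+|J|.
$$

If $|I|\ge W/5$, we have (i). Otherwise $|J|\ge W/5$, and we route $J$.

Fix an integral flow $g$ that sends $T'$ to $\omega$. Write $a_j^-$ and $b_j^-$ for the nodes at which these terminals inject flow.

For $j\in J$, both $T+a_j$ and $T+b_j$ are independent, while $T+a_j+b_j$ is dependent by the maximality of $I$. Thus $a_j\in\operatorname{span}(T+b_j)$. It follows that $T'-a_j+b_j$ spans $T'$. It has the same size as $T'$, so it is independent. Subtracting $g$ from a flow for this set shows that the residual network of $g$ contains a path $H_j$ from $b_j^-$ to $a_j^-$.

The residual network has no path from $b_j^-$ to $\omega$, and none from $b_j^-$ to $a_{j'}^-$ with $j'\in J\setminus\{j\}$. Augmenting along such a path, possibly of length zero, would show that $T'+b_j$ or $T'+b_j-a_{j'}$ is independent. Both sets contain the dependent set $T+a_j+b_j$.

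Consequently the paths $H_j$ avoid $\omega$. They are also pairwise node-disjoint, since a common node of $H_j$ and $H_{j'}$ would give a residual path from $b_j^-$ to $a_{j'}^-$.

Each $H_j$ projects to a $b_j$–$a_j$ walk in the graph. Each vertex has only two nodes in the network, so it lies on at most two of these walks. Shortening the walks to paths gives (ii). ∎

The second lemma routes through two intersecting path systems. Simply adding the paths from the terminals to these systems would give congestion 3, so we first merge those paths into one of the systems.

**Lemma 7.** *Let $\mathcal R$ (red) and $\mathcal Q$ (blue) be two feasible families of paths. Let $\Gamma$ be a $\kappa$-connected bipartite graph with node classes $\mathcal R$ and $\mathcal Q$ and at most $2m$ nodes, in which adjacent paths share a vertex. Let $1\le q\le\kappa^2/(16m)$.*

*Suppose the $2q$ terminals of $q$ demands start a feasible family of paths $P_1,\dots,P_{2q}$, where $P_i$ ends on a blue path $Q_i$, and $Q_1,\dots,Q_{2q}$ are distinct members of $\mathcal Q$. Then one can find a routing of these demands in polynomial time.*

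*Proof.* The graph $\Gamma$ is bipartite with minimum degree at least $\kappa$. Hence $\kappa\le m$, and so $q\le\kappa/16$.

*Merging with the red paths.* Replace every vertex $v$ by $c(v)$ copies, making copies of adjacent vertices adjacent. Lift the $P_i$ to pairwise disjoint paths in this graph. Separately, lift the red paths to pairwise disjoint paths.

Send a token along each $P_i$, starting at its terminal, with only one token moving at a time. A token advances until it is parked by the rules below. It retires if it has to advance beyond the end of its path.

- When a red path $R$ is visited for the first time, choose a neighbour $Q(R)$ of $R$ in $\Gamma$ that differs from $Q_1,\dots,Q_{2q}$ and from all earlier choices. Let $e(R)$ be a vertex of the lifted path $R$ that is a copy of a vertex of $Q(R)$. Park the visiting token where it is.
- When a token reaches a red path $R$ that already holds a parked token, compare their distances to $e(R)$ along $R$. The closer token is parked, with ties broken arbitrarily. The other continues along its own path.

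The process ends because tokens only move forward. Every visited red path holds exactly one parked token, so at most $2q$ red paths are visited. Thus fewer than $4q\le\kappa$ blue paths are excluded when we choose $Q(R)$, and the choice is always possible. Moreover, among all vertices of $R$ ever visited, the position of its parked token is closest to $e(R)$.

If token $i$ retires, set $P_i'=P_i$, and call $Q_i$ its *landing path*. If it ends parked at $u\in R$, let $P_i'$ follow $P_i$ to $u$ and then follow $R$ to $e(R)$. Its landing path is then $Q(R)$. The $2q$ landing paths are distinct.

The part of $R$ appended after $u$ contains no visited vertex, because its vertices are strictly closer to $e(R)$ than $u$ is. Different tokens append parts of different red paths. Hence the $P_i'$ and the unvisited red paths are pairwise disjoint. After projecting to the original graph and shortening walks to paths, they form one feasible family $\mathcal F$.

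*Joining the landing paths.* Process the demands in turn. For each, we join its two landing paths by a path in $\Gamma$ with at most $4m/\kappa$ inner nodes.

Call a node of $\Gamma$ *blocked* if it is a visited red path, a landing path, or an inner node used for an earlier demand. The number of blocked nodes is at most

$$
4q+\frac{4mq}{\kappa}\le\frac{8mq}{\kappa}\le\frac\kappa2 .
$$

By Menger's theorem, $\Gamma$ has $\kappa$ internally disjoint paths between the two landing nodes. At least $\kappa/2$ of them have no blocked inner node. One of these has at most $2m/(\kappa/2)=4m/\kappa$ inner nodes, as required.

Assign to the demand its two paths $P_i'$ and all red and blue paths on the chosen path in $\Gamma$. Their union is connected and contains both terminals, so it contains a path for the demand. Each member of $\mathcal F$ and each member of $\mathcal Q$ is assigned to at most one demand. Both families are feasible, so each vertex $v$ is used at most $2c(v)$ times. ∎

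## 5. Routing in a core

**Theorem 8.** *In a core with vertex set $U$ and weight $F$, one can route at least $F/(2^{12}s^5t^2)$ demands inside $G[U]$ in polynomial time.*

*Proof.* Work in $G[U]$, with the demands that label objects of the core. If $F\le2^{12}s^5t^2$, route one demand inside its object. Otherwise put

$$
m=\Big\lceil\frac F{2s}\Big\rceil,\qquad
\kappa=\Big\lfloor\frac m{4s^2t}\Big\rfloor,\qquad
q=\Big\lfloor\frac{\kappa^2}{16m}\Big\rfloor .
$$

Then $m\le F$ and $\kappa\ge m/(8s^2t)$. Hence

$$
\frac{\kappa^2}{16m}\ge\frac{m}{2^{10}s^4t^2}\ge\frac{F}{2^{11}s^5t^2}\ge2 .
$$

Also $q\le\kappa/(64s^2t)$. It follows that

$$
\kappa\le\frac F{2t}
\qquad\text{and}\qquad
\frac F{2^{12}s^5t^2}\le q\le\frac\kappa{5(s+1)}. \tag{1}
$$

We will route at least $q$ demands.

**Step 1: integral spiders.** A *spider* consists of a vertex, its *centre*, and $s$ paths, its *legs*. The $\ell$-th leg runs from the centre to $B_\ell$. The legs may overlap. The vertex set of a spider is full.

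Call a full set *light* if the objects meeting it have total weight less than $F/(2t)$. We construct $m$ spiders, none of them light, such that for each $\ell$ their $\ell$-th legs form a feasible family.

Maintain a list of pairwise disjoint light full sets, initially empty. By the definition of a core, it always has fewer than $t$ members. Temporarily delete the listed sets, together with all objects meeting them. The remaining objects have weight at least $F/2$. Let $y_i$ be the remaining weight with label $i$.

In the remaining graph, let $M_\ell$ be the linkage matroid on the terminals $a_i$ with $y_i>0$, with infinite sink capacity on $B_\ell$ and zero elsewhere. Every remaining object contains a path from its terminal $a_i$ to $B_\ell$. Thus $y$ is sendable for each $\ell$.

Choose an inclusion-maximal set $T$ that is independent in all of $M_1,\dots,M_s$. Every terminal is spanned by $T$ in at least one of these matroids. By (G2),

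$$
F/2\le\sum_iy_i\le s|T|,
$$

so $|T|\ge m$. Apply (G1) to $m$ members of $T$, once for each $\ell$. This gives $m$ spiders with feasible families of legs.

If one of these spiders is light, add its vertex set to the list and start again. It is disjoint from all listed sets, so there are at most $t-1$ restarts. At the end no spider is light. Restore all deleted vertices and objects.

**Step 2: two families of legs that intersect densely.** No $t$ of the spiders are pairwise disjoint. By Turán's theorem, their intersection graph has average degree $d$ with $d+1\ge m/t$. So there are at least $m^2/t$ ordered pairs of intersecting spiders, where a spider may be paired with itself.

By averaging, there are indices $\ell,\ell'$ such that, for at least $m^2/(s^2t)$ ordered pairs, the $\ell$-th leg of the first spider meets the $\ell'$-th leg of the second.

Colour the $\ell$-th legs red and the $\ell'$-th legs blue, using two copies of the family if $\ell=\ell'$. The bipartite red–blue intersection graph has $2m$ nodes and average degree at least $m/(s^2t)\ge4\kappa$. By Mader's theorem it has a $\kappa$-connected subgraph $\Gamma$.

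**Step 3: attaching demands to $\Gamma$.** Choose $\kappa$ blue nodes of $\Gamma$. They are legs of distinct spiders $\Sigma_1,\dots,\Sigma_\kappa$. Let the sink capacity $\sigma(v)$ be the number of these spiders with centre $v$.

By (1), each $\Sigma_j$ meets objects of total weight at least $\kappa$. We can therefore assign to each $\Sigma_j$ in turn exactly one unit of previously unassigned weight from objects that meet it, splitting objects if necessary. Let $w_i\le1$ be the total assigned weight with label $i$. Then $\sum_iw_i=\kappa$.

For each portion of an object $X$ with label $i$ assigned to $\Sigma_j$, send its weight from $a_i$ to the centre of $\Sigma_j$, along a path in $X\cup\Sigma_j$. A vertex $v$ lies in objects of weight at most $c(v)$ and in at most $s\,c(v)$ spiders. Its load is therefore at most $(s+1)c(v)$. The sink capacities are respected. The same construction works from the terminals $b_i$.

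Thus $z=w/(s+1)$ satisfies the hypothesis of Lemma 6, with $W=\kappa/(s+1)$. By (1), that lemma returns at least $q$ demands.

In outcome (ii) they are already routed. In outcome (i), keep exactly $q$ of them. By (G1), their terminals start a feasible family of paths with at most $\sigma(v)$ paths ending at $v$. Each chosen blue leg contains the centre of its spider, so these paths can be assigned distinct blue nodes of $\Gamma$ on which they end. Lemma 7 routes all $q$ demands. ∎

*Proof of Theorem 3.* Apply Theorem 4, and then apply Theorem 8 to each core. The cores are vertex-disjoint. Hence the union of their routings still has congestion 2, and no demand is routed twice. ∎

This completes the proof of Theorem 1.

## 6. Consequences

*Proof of Corollary 2.* Take infinite vertex capacities and $d_i=\infty$. Tardos and Vazirani [TV], building on [KPR], proved that in a $K_{r,r}$-minor-free graph the minimum multicut has capacity $O(r^3)\cdot\mathrm{LP}$. Apply this and Theorem 1 with $r=s=t=\max\{h,3\}$. Half of the resulting integral multiflow is a feasible half-integral multiflow. If all capacities are at least 2, the integral multiflow itself is feasible. ∎

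Weights $\pi$ on the terminals of a graph, with total $|\pi|$, are *well-linked* if one can simultaneously send $\pi(u)\pi(v)/|\pi|$ units of fractional flow between every two terminals $u,v$ within the capacities. The decomposition of [CKS05] reduces a routing instance to well-linked instances, but it loses a logarithmic factor even in planar graphs. A constant loss was known for edge capacities and bounded treewidth [EMPR].

**Corollary 9.** *Let $G$ be $K_h$-minor-free, with all $d_i=1$. One can find in polynomial time vertex-disjoint subgraphs and numbers $z_i\in[0,1]$ with $\sum_iz_i\ge\mathrm{LP}/2^{O(h)}$, such that:*

- *each demand with $z_i>0$ has both terminals in one of the subgraphs;*
- *in each subgraph, the weights $\pi(a_i)=\pi(b_i)=z_i$ are well-linked.*

*Proof.* Subdivide the edges and truncate the capacities at $k$. Apply Theorem 4 to an optimal fractional solution, with $s=t=\max\{h,3\}$. In a core of weight at most $2^{12}s^5t^2$, give one of its demands the value $z_i=1$.

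In a larger core, follow the proof of Theorem 8, but in Step 3 assign weight to only $2q$ of the spiders. Then $\sum_iw_i=2q$. Lemma 7, applied with one-vertex paths at the centres, routes any perfect matching of these $2q$ centres with congestion 2. Averaging over all perfect matchings sends $1/(2q-1)$ units between every two centres, again with congestion 2.

Give $a_i$ and $b_i$ the weight $w_i$. By Step 3, all terminals can send their weights to the centres with congestion $2(s+1)$, and each spider receives 2 units. Route the product demands through the centres in proportion to these flows. This requires at most $2\cdot2/(4q)=1/q$ units between any two centres, which costs congestion at most 4.

The total congestion is at most $2s+6$, so $z=w/(2s+6)$ is well-linked. The bound on $\sum_iz_i$ follows from (1) and Theorem 4. ∎

**What remains open.** The constants have not been optimized, and I do not know whether the factor $2^{O(h)}$ can be made polynomial in $h$. The proof does not cover demands with different profits, or routing all demands with constant congestion.
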